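\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dan}{\dim_{an}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{A Torelli Theorem for Quadrics\\ in Motivic Homotopy Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth projective quadric in characteristic different from \(2\) is determined by its MW-motive together with the diagonal, and even by its Chow motive modulo \(2\) together with the powers of the hyperplane class. In particular, \(\A^1\)-weakly equivalent quadrics are isomorphic, and the same holds for their twisted forms of dimension at least \(3\). The proof rests on a version of Sylvester's law of inertia that classifies quadratic forms over an arbitrary field of characteristic different from \(2\).

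As an application, we find quadrics over extensions of \(\mathbb{C}\) whose Chow motives are isomorphic and whose MW-motives are not.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: 11E04, 11E81, 14C15, 14F42

\noindent Keywords and Phrases: Quadric, MW-motive, Motivic equivalence, Pfister form, Motivic measure

\section{Introduction}
The projective bundle theorem of N. Yang (see \cite{Y}) splits the MW-motive of a projective space by means of the pairs \((h^i,h^{i+1})\), where \(h\) is the hyperplane class and \(i\) is odd, so that \(Sq^2(h^i)=h^{i+1}\). It is natural to ask how much of a variety is remembered by its motive and by such classes. This is part of the problem of classifying smooth proper varieties up to \(\A^1\)-weak equivalence, studied by A. Asok and F. Morel in \cite{AM}. For projective bundles some information is lost, since Hirzebruch surfaces of the same parity are \(\A^1\)-weakly equivalent (see \textit{loc. cit.}).

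For quadrics, the question is whether motives classify quadratic forms up to similarity. A. Vishik proved that two quadrics of the same dimension have isomorphic Chow motives if and only if their forms have equal Witt indices over all field extensions (see \cite[Theorem 4.18]{Vi1}). O. Izhboldin showed that this implies similarity for forms of odd dimension or of dimension at most \(6\), and he gave counterexamples in every even dimension \(\geq 8\) other than \(12\) (see \cite{I1}, \cite{I2}). D. Hoffmann obtained positive results over special fields in \cite{Ho2}. T. Bachmann and A. Vishik proved in \cite{BV} that a form \(q\) is determined by the motive of the \emph{affine} quadric \(\{q=1\}\).

We show that, for projective quadrics, the information missing from the Chow motive is supplied by the multiplicative structure. Our main theorem is the following (see Theorem \ref{torelli}), where \(Ch=CH/2\):
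\begin{theorem}\label{main}
Let \(Q_1,Q_2\) be smooth projective quadrics of dimension \(d\geq 1\) over \(k\). The following are equivalent.
\begin{enumerate}
\item The varieties \(Q_1\) and \(Q_2\) are isomorphic.
\item They are \(\A^1\)-weakly equivalent.
\item Their MW-motives are isomorphic compatibly with the diagonals.
\item Their Chow motives modulo \(2\) are isomorphic compatibly with the diagonals.
\item There is a \(\varphi\in Ch_d(Q_1\times Q_2)\) with \(\varphi_*(h^j)=h^j\) and \(\varphi^*(h^j)=h^j\) for all \(j\geq 0\).
\end{enumerate}
\end{theorem}
Twisted forms of quadrics are rigid as well (see Theorem \ref{twisted}). Thus an algebra of degree at least \(5\) with orthogonal involution is determined by the \(\A^1\)-homotopy type of its involution variety.
\begin{theorem}
Let \(X_1,X_2\) be varieties over \(k\) that become smooth quadrics of dimension \(d\geq 3\) over \(\bar{k}\). If they are \(\A^1\)-weakly equivalent, they are isomorphic.
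\end{theorem}
If \(d=2m\) and the Witt indices are known to agree, our argument uses only the pair \((h^m,h^{m+1})\). For odd \(m\) this is one of the pairs of \cite{Y}, and we obtain a statement about MW-motives with no additional structure (see Theorem \ref{finer}):
\begin{theorem}
For every \(e\geq 3\) there are quadrics of dimension \(2^e-2\) over a field containing \(\mathbb{C}\) whose integral Chow motives are isomorphic and whose MW-motives are not.
\end{theorem}
We do not know whether the MW-motive alone determines every quadric.

The first step of the proof concerns quadratic forms only. Two real forms of dimension \(N\) are distinct exactly when one has a positive definite subspace and the other a negative definite subspace, of total dimension greater than \(N\). We replace the two signs by two cosets of the group \(D(\psi)\) of values of a Pfister form (see Theorem \ref{inertia}):
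\begin{theorem}\label{maininertia}
Two quadratic forms \(q_1,q_2\) of dimension \(N\) over a field \(K\) are non-isometric if and only if there exist an extension \(L/K\), a Pfister form \(\psi\) over \(L\), scalars \(b_1,b_2\in L^*\) and subforms \(w_i\subseteq(q_i)_L\) such that
\[w_i\subseteq b_i\psi,\qquad b_1b_2\notin D(\psi),\qquad \dim w_1+\dim w_2>N.\]
\end{theorem}
We choose the slots of \(\psi\) one at a time, by averaging a Witt index over all choices of the next slot. The average is taken with respect to a motivic measure that vanishes on the splitting varieties of a given Pfister form. The second step attaches a scalar \(a\in k^*/k^{*2}\) to the correspondence \(\varphi\), and shows that the subforms produced by the first step cannot exist for \(q_1\) and \(aq_2\).

Several of the ingredients have earlier sources. That the multiplicative structure of a motive can give a Torelli theorem was observed for K3 surfaces by L. Fu and C. Vial in \cite{FV}. Our measure is built from weight complexes and numerical Morava K-theory, as in the work \cite{DV} of P. Du and A. Vishik. It is modelled on the invertible Morava motives of A. Lavrenov and P. Sechin, who suggest in \cite{LS} that numerical Morava motives should provide motivic measures. Proposition \ref{bundle} is a numerical version, in families, of a splitting theorem of P. Sechin and N. Semenov (see \cite{SS}), and the Tate summands in its proof are those of \cite{GLPS}. The localization in Section \ref{sectorelli} uses the \v{C}ech motives of \cite{Vo} in the manner of \cite{Vi2}.

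\textbf{Organization of this article. }Section \ref{secforms} collects the facts we need about quadratic forms. Section \ref{secmeasure} constructs the measure, and Section \ref{secinertia} deduces the law of inertia from three of its properties. Section \ref{sectorelli} defines the scalar \(a\) and proves the Torelli theorem together with its two applications.

\textbf{Conventions. }All fields have characteristic different from \(2\). The field \(k\) is perfect (but see Remark \ref{imperfect}), and it is infinite whenever MW-motives occur, for which we refer to \cite{BCDFO}. We set \(pt=Spec(k)\). A variety is a reduced separated scheme of finite type. Quadratic forms are nondegenerate, and \(w\subseteq q\) means that \(w\) is isometric to a subform of \(q\). We write \(Q(q)\) for the projective quadric of \(q\) (empty if \(\dim q\leq 1\)), \(D(q)\) for its set of nonzero values, \(i_W(q)\) for its Witt index, \(q_{an}\) for its anisotropic part and \(\dan q=\dim q_{an}\). The hyperbolic plane is \(\HH\).

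\section{Quadratic Forms and Maximal Fields}\label{secforms}
The reference for this section is \cite{EKM}. We use the following classical facts freely.
\begin{enumerate}
\item[(Q1)] Let \(\psi\) be a Pfister form. If it is isotropic, it is hyperbolic. The set \(D(\psi)\) is a group, and \(b\in D(\psi)\) if and only if \(b\psi\cong\psi\). This group contains all norms from finite extensions over which \(\psi\) is isotropic. If \(\psi\) is a subform of a Pfister form \(\pi\) of twice its dimension, then \(\pi\cong\psi\perp-c\psi\) for some \(c\).
\item[(Q2)] (Cassels--Pfister) If a nonzero anisotropic form \(\pi\) becomes hyperbolic over the function field of an anisotropic form \(\theta\), then \(\theta\) is similar to a subform of \(\pi\).
\item[(Q3)] (Knebusch) The anisotropic part of a non-hyperbolic form of even dimension is, over a suitable field extension, similar to a Pfister form of dimension at least \(2\).
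\item[(Q4)] (Springer) Anisotropic forms stay anisotropic over extensions of odd degree. If \(\theta\) and \(\theta'\) are anisotropic over \(K\), then \(\theta\perp t\theta'\) is anisotropic over \(K((t))\).
\item[(Q5)] Anisotropic forms \(\theta,\theta'\) have a common subform of dimension \(i_W(\theta\perp-\theta')\).
\end{enumerate}

\begin{definition}
Two forms \(q_1,q_2\) of the same dimension over \(K\) are motivically equivalent if \(i_W((q_1)_L)=i_W((q_2)_L)\) for every extension \(L/K\).
\end{definition}
\begin{proposition}\label{equiv}
Let \(q_1,q_2\) be forms of dimension \(d+2\geq 3\) over a field \(K\), with quadrics \(Q_1,Q_2\).
\begin{enumerate}
\item They are motivically equivalent if and only if the Chow motives of \(Q_1\) and \(Q_2\) are isomorphic, with either \(\Z\) or \(\Z/2\) as coefficients.
\item If they are motivically equivalent, and \(d\) is odd or \(d\leq 4\), then they are similar.
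\item If some \(\varphi\in Ch_d(Q_1\times Q_2)\) satisfies \(\varphi_*(h^j)=h^j\) and \(\varphi^*(h^j)=h^j\) for all \(j\), then they are motivically equivalent.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1) see \cite[Theorem 4.18]{Vi1} and \cite{Ha}, and for (2) see \cite{I1}.

For (3), suppose that \(i_W((q_1)_L)>j=i_W((q_2)_L)\). Let \(l\) be the class of a linear subspace of dimension \(j\) of \((Q_1)_L\). Then
\[\deg(h^j\cdot\varphi_*(l))=\deg(\varphi^*(h^j)\cdot l)=1\in\Z/2.\]
Over \(L(t_1,\dots,t_j)\), the form \(q_2\) has the anisotropic subform \(((q_2)_L)_{an}\perp\langle t_1,\dots,t_j\rangle\) of codimension \(j\). The restriction of \(\varphi_*(l)\) to its quadric is a zero-cycle of odd degree, contradicting (Q4). The opposite inequality is excluded by transposing \(\varphi\).
\end{proof}

\begin{definition}
Let \(\pi\) be a Pfister form of dimension \(2n\geq 2\) over \(K\). A perfect extension \(L/K\) is \(\pi\)-maximal if \(\pi_L\) is anisotropic and every anisotropic form over \(L\) is a subform of \(\pi_L\).
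\end{definition}
Over such a field we have \(D(\pi)=L^*\), so \(b\pi\cong\pi\) for all \(b\in L^*\). Taking the orthogonal complement of \(\theta_{an}\) in \(\pi\), we see that every form \(\theta\) over \(L\) satisfies
\begin{equation}\label{complement}
\dan\theta+\dan(\theta\perp-\pi)=2n.
\end{equation}
\begin{proposition}\label{maximal}
If \(\pi\) is anisotropic over \(K\), then \(K\) has a \(\pi\)-maximal extension.
\end{proposition}
\begin{proof}
We use Merkurjev's tower construction. Set \(K_0=K\). Given \(K_j\), well-order the forms of dimension at least \(2\) over it. Go through them in order, and pass to the function field of the form whenever it is still anisotropic and this step leaves \(\pi\) anisotropic. Let \(K_{j+1}\) be the union of the resulting fields, and put \(L=\bigcup_jK_j\).

Let \(\theta\) be anisotropic over \(L\) with \(\dim\theta\geq2\). It is defined over some \(K_j\), and it was skipped at its turn. So \(\pi\) is hyperbolic over \(L(\theta)\), and \(\theta\) is similar to a subform of \(\pi\) by (Q2). In particular \(\pi\perp\langle-b\rangle\) is isotropic for every \(b\in L^*\). Hence \(b\pi\cong\pi\), and all anisotropic forms are subforms of \(\pi\). Finally, passing to the perfect closure changes neither the square classes nor anisotropy.
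\end{proof}

\section{A Motivic Measure Attached to a Pfister Form}\label{secmeasure}
In this section \(\pi\) is an anisotropic Pfister form of dimension \(2n\geq 4\) over \(k\). A variety is called \emph{negligible} if \(\pi\) is isotropic over the residue field of each of its points. For a variety \(B\) and \(t\in O(B)^*\), we put
\[S_t=\{(b,y)\in B\times\A^{2n}\mid\pi(y)=t(b)\}.\]
Our goal is the following.
\begin{theorem}\label{measure}
There is a homomorphism of groups \(\mu:K_0(Var/k)\longrightarrow\Q\) such that
\begin{enumerate}
\item[(M1)] \(\mu(pt)=1\), and \(\mu(X\times\A^1)=\mu(X)\) for every \(X\);
\item[(M2)] \(\mu(X)=0\) if \(X\) is negligible;
\item[(M3)] \(\mu(S_t)=2\mu(B)\) for every variety \(B\) and every \(t\in O(B)^*\).
\end{enumerate}
\end{theorem}
We will repeatedly use two elementary facts. First, varieties over \(B\) whose fibres over every point of \(B\) are isomorphic have the same class in \(K_0(Var/B)\), by spreading out. Second, every form \(\theta\) satisfies
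\begin{equation}\label{iso}
[Q(\HH\perp\theta)]=1+[\A^1][Q(\theta)]+[\A^1]^{\dim\theta}.
\end{equation}

Let \(\mathbb{L}\) be the Lazard ring. The Honda formal group law over \(\F_2\) with \(2\)-series \([2](x)=x^n\) is classified by a homomorphism of ungraded rings \(\mathbb{L}\longrightarrow\F_2\). Denote its kernel by \(\mathfrak{m}\) and put \(\Lambda=\mathbb{L}_{\mathfrak{m}}\). We also write \(\mathfrak{m}\) for the maximal ideal of \(\Lambda\). The periodic algebraic cobordism spectrum is an \(E_{\infty}\)-ring (see \cite[\S 16]{BH}), hence so is its localization
\[E=\Big(\bigoplus_{i\in\Z}\Sigma^{2i,i}MGL\Big)_{\mathfrak{m}}.\]
It is \(2\)-local, so the exponential characteristic of \(k\) is invertible in \(E\).

For a smooth variety \(B\), let \(\mathcal{D}(B)\) be the homotopy category of \(E\)-modules over \(B\), with unit \(\one\). Denote by \(E_B(X)\) the free module on a smooth \(B\)-scheme \(X\), and omit \(B\) if \(B=pt\). We have Gysin triangles, the projective bundle theorem and Poincar\'e duality (see \cite{D}), and all twists \((i)[2i]\) are trivial. We use the following known results.
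\begin{enumerate}
\item[(E1)] We have \(E^{0,0}(pt)=\Lambda\), and \(E^{j,0}(X)=0\) for \(X\) smooth and \(j>0\). If \(X\) is connected, the \(\Lambda\)-module \(E^{0,0}(X)\) is generated by \(1\) and by classes coming from \(MGL^{2i,i}(X)\) with \(i>0\). This follows from the slice spectral sequence \(H^{*,*}(X,\Z_{(2)})\otimes\mathbb{L}\Longrightarrow MGL_{(2)}^{*,*}(X)\) (see \cite[\S 8]{Hy}).
\item[(E2)] Rationally, \(MGL\) is a polynomial algebra over motivic cohomology (see \cite[\S 10]{NSO}).
\item[(E3)] The thick subcategory \(\mathcal{D}^c\subseteq\mathcal{D}(pt)\) generated by the \(E(X)\) with \(X\) smooth and projective contains \(E(X)\) for every smooth \(X\) (see \cite{R}).
\end{enumerate}
For \(M\in\mathcal{D}^c\), define the \(\F_2\)-vector space
\[F(M)=\Hom(\one,M)/\{x\mid y\circ x\in\mathfrak{m}\text{ for all }y:M\longrightarrow\one\}.\]
This is an additive functor with \(F(\one)=\F_2\).
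\begin{proposition}\label{euler}
There are functions \(\chi:\mathcal{D}^c\longrightarrow\Z\) and \(g:\mathcal{D}^c\longrightarrow\mathbb{N}\) with the following properties.
\begin{enumerate}
\item The function \(\chi\) is additive in distinguished triangles. The function \(g\) is invariant under shifts, additive in direct sums and subadditive in distinguished triangles. We have \(|\chi|\leq g\).
\item If \(X\) is smooth and projective, then \(\chi(E(X))=\dim F(E(X))\).
\item The rule \(\chi(X)=\chi(E(X))\) for smooth \(X\) defines a homomorphism \(K_0(Var/k)\longrightarrow\Z\) with \(\chi(pt)=1\) and \(\chi(X\times\A^1)=\chi(X)\).
\end{enumerate}
\end{proposition}
\begin{proof}
Let \(\mathcal{H}\) be the category of direct summands of the \(E(X)\) with \(X\) smooth and projective. By duality and (E1), we have \(\Hom(\mathcal{H},\mathcal{H}[j])=0\) for \(j>0\). So \(\mathcal{H}\) is the heart of a bounded weight structure on \(\mathcal{D}^c\) (see \cite[Theorem 4.3.2 and Proposition 5.2.2]{Bo}). Hence there is an exact weight complex functor \(w:\mathcal{D}^c\longrightarrow K^b(\mathcal{H})\) extending the identity of \(\mathcal{H}\) (see \cite[Corollary 3.5]{So}).

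The functor \(F\) takes finite-dimensional values on \(\mathcal{H}\). Indeed, if \(\dim F(E(X))\geq s\), there are \(x_1,\dots,x_s\) and \(y_1,\dots,y_s\) such that \(\det(y_j\circ x_i)\) is a unit of \(\Lambda\). By (E2), the pairing \((x,y)\mapsto y\circ x\) is rationally the intersection pairing on \(CH^*(X)\otimes\Lambda_{\Q}\). So \(s\) is at most the rank of \(CH^*(X)\) modulo numerical equivalence, which is finite.

Let \(\chi(M)\) be the Euler characteristic of the complex \(F(w(M))\), and let \(g(M)\) be the total dimension of its homology. Then (1) and (2) are clear. The Gysin triangle gives \(\chi(X)=\chi(Z)+\chi(X\setminus Z)\) for a smooth closed subvariety \(Z\) of a smooth \(X\). Since \(k\) is perfect, every variety has a stratification with smooth strata, and any two of them have a common refinement. This gives (3).
\end{proof}
By (\ref{iso}), multiplying a variety by the quadric of a hyperbolic form of dimension \(N\) multiplies \(\chi\) by \(N\). The next two propositions say that \(\chi\) treats the multiples \(\pi\perp-t\pi\) as if they were hyperbolic, but does not treat \(\pi\) in this way.
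\begin{proposition}\label{bundle}
Let \(B\) be a variety, \(t\in O(B)^*\), and let \(P_t\subseteq\PP^{4n-1}_B\) be the quadric bundle of \(\pi\perp-t\pi\). Then \(\chi(P_t)=4n\chi(B)\).
\end{proposition}
\begin{proof}
We may assume that \(B\) is smooth, with structure map \(p\). We write \(\chi\) and \(g\) also for \(\chi\circ p_{\#}\) and \(g\circ p_{\#}\). The composite
\[\one^{\oplus 4n}\cong E_B(\PP^{4n-1}_B)\longrightarrow E_B(P_t)\longrightarrow E_B(\PP^{4n-1}_B)\cong\one^{\oplus 4n}\]
of the Gysin map and the inclusion is multiplication by \(c_1(O(2))=[2](c_1(O(1)))\). Its matrix has entries in \(\Lambda\). Modulo \(\mathfrak{m}\) it is, up to transposition, the matrix of multiplication by \(x^n\) on \(\F_2[x]/(x^{4n})\), which has rank \(3n\). As \(\Lambda\) is local, some minor of size \(3n\) is invertible. Hence
\[E_B(P_t)\cong\one^{\oplus 3n}\oplus\mathcal{K}\]
for some \(\mathcal{K}\in\mathcal{D}(B)\).

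The form \(\pi\perp-t\pi\) is hyperbolic at the generic points of \(P_t\) by (Q1). The Witt group of a local ring of a smooth variety injects into that of its fraction field (see \cite{O}). So, by Witt cancellation, \(P_t\) has a finite covering by open sets over which the form is hyperbolic. If \(U\) is an intersection of some of them, then \(E_B(P_t)\otimes E_B(U)\cong E_B(U)^{\oplus 4n}\). Therefore
\[(\mathcal{K}^{\otimes(j+1)}\otimes E_B(U))\oplus(\mathcal{K}^{\otimes j}\otimes E_B(U))^{\oplus 3n}\cong(\mathcal{K}^{\otimes j}\otimes E_B(U))^{\oplus 4n}.\]
So both \(\chi\) and \(g\) of \(\mathcal{K}^{\otimes j}\otimes E_B(U)\) are \(n^j\) times their values at \(j=0\). The Mayer--Vietoris triangles now give
\[\chi(\mathcal{K}^{\otimes j}\otimes E_B(P_t))=n^j\chi(P_t),\qquad g(\mathcal{K}^{\otimes j}\otimes E_B(P_t))\leq Cn^j\]
with \(C\) independent of \(j\).

Put \(a_j=\chi(\mathcal{K}^{\otimes j})\). Since \(\mathcal{K}^{\otimes j}\) is a summand of \(\mathcal{K}^{\otimes j}\otimes E_B(P_t)\), we have \(|a_j|\leq Cn^j\). On the other hand \(a_{j+1}+3na_j=n^j\chi(P_t)\) and \(a_0=\chi(B)\), so
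\[a_j-n^j\frac{\chi(P_t)}{4n}=(-3n)^j\Big(\chi(B)-\frac{\chi(P_t)}{4n}\Big).\]
The left hand side is \(O(n^j)\), which forces \(\chi(B)=\chi(P_t)/4n\).
\end{proof}
\begin{proposition}\label{nonsplit}
We have \(\chi(Q(\pi))\leq n\).
\end{proposition}
\begin{proof}
Write \(\pi=\theta\perp\theta'\) with \(\dim\theta=n+1\), and let \(p:Z=Q(\theta)\longrightarrow pt\) be the structure map. Then \(\dim Z=n-1\). We first show that \(\chi(Z)\leq 1\). By duality, \(\chi(Z)\) is the rank modulo \(\mathfrak{m}\) of the pairing \(p_*(xy)\) on \(E^{0,0}(Z)\).

Let \(x\in MGL^{2i,i}(Z)\) with \(i>0\). Then \(p_*(x)\in\mathbb{L}_{(2)}\) is homogeneous of dimension less than \(n-1\). Its Chern numbers are degrees of zero-cycles on \(Z\), so they are even by (Q4). The ideal of classes with even Chern numbers is generated by the coefficients of the universal \(2\)-series (see \cite{La}). The coefficient of its term of degree \(j+1\) has dimension \(j\), and it lies in \(\mathfrak{m}\) if \(j<n-1\). Hence \(p_*(x)\in\mathfrak{m}\). By (E1), the rank of the pairing is at most \(1\).

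Now we compute \(\chi(Z\times Q(\pi))\) in two ways. Over every point of \(Z\) the form \(\pi\) is hyperbolic, so this number equals \(2n\chi(Z)\leq 2n\). Over every point of \(Q(\pi)\) we have \(\theta\cong\HH\perp-\theta'\), so by (\ref{iso}) it equals
\[2\chi(Q(\pi))+\chi(Q(\theta')\times Q(\pi)).\]
The last term is nonnegative by Proposition \ref{euler}, (2). The statement follows.
\end{proof}
\begin{proof}[Proof of Theorem \ref{measure}]
By Proposition \ref{nonsplit} we may define
\[\mu(X)=\frac{2n\chi(X)-\chi(X\times Q(\pi))}{2n-\chi(Q(\pi))}.\]
Property (M1) is clear. If \(X\) is negligible, then \(\chi(X\times Q(\pi))=2n\chi(X)\), which is (M2).

By Proposition \ref{bundle}, applied to \(X\) and to \(X\times Q(\pi)\), we have \(\mu(X\times_BP_t)=4n\mu(X)\) for every variety \(X\) over \(B\). Over every point of \(P_t\) we have \(t\pi\cong\pi\), so \(S_t\times_BP_t\) and \(S_1\times_BP_t\) have isomorphic fibres over \(P_t\). Hence \(\mu(S_t)=\mu(S_1)\). Write \(\pi=\langle1\rangle\perp\pi'\). Then
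\[[S_1]=[B]\cdot\big([Q(\HH\perp\pi')]-[Q(\pi)]\big).\]
The varieties \(B\times Q(\pi')\) and \(B\times Q(\pi)\) are negligible, so (\ref{iso}) gives \(\mu(S_1)=2\mu(B)\).
\end{proof}

\section{The Law of Inertia}\label{secinertia}
Up to Corollary \ref{pfister}, we keep \(k\), \(\pi\), \(n\) and \(\mu\) from Section \ref{secmeasure}. We call a nonzero vector \emph{normalized} if its first nonzero coordinate is \(1\). The normalized vectors of length \(N\) form a disjoint union of affine spaces, which has the class of \(\PP^{N-1}\).

We first show that \(\mu\) computes Witt indices over \(\pi\)-maximal fields.
\begin{proposition}\label{fubini}
Let \(B\) be a variety and \(\theta\) be a form on \(O_B^{\oplus N}\). Suppose that \(i_W(\theta_b)=i\) for every \(\pi\)-maximal \(L/k\) and every \(b\in B(L)\). Then the quadric bundle \(Q(\theta)\subseteq\PP^{N-1}_B\) satisfies \(\mu(Q(\theta))=2i\mu(B)\).
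\end{proposition}
\begin{proof}
Let \(R\) be the quotient of the ring \(K_0(Var/B)\otimes\Q\) by the ideal
\[\{\xi\mid\mu(\xi\zeta)=0\text{ for all }\zeta\}.\]
Then \(\mu\) factors through \(R\). In \(R\) we have \([\A^1_B]=1\), negligible varieties vanish, and (M3) holds as an equality of classes for every variety over \(B\). Put \(x=[Q(\theta)]\in R\).

Let \(Fl_j\) be the variety over \(B\) of totally isotropic flags \(U_1\subset\dots\subset U_j\) with \(\dim U_s=s\). At a point of \(Fl_j\) we have \(\theta\cong j\HH\perp\theta'\), and the fibre of \(Fl_{j+1}\) over this point is \(Q(\theta')\). So (\ref{iso}) gives \([Fl_{j+1}]=[Fl_j](x-2j)\). The variety \(Fl_{i+1}\) is negligible, because a residue field over which \(\pi\) is anisotropic would embed in a \(\pi\)-maximal field by Proposition \ref{maximal}. Therefore
\begin{equation}\label{lower}
\prod_{j=0}^{i}(x-2j)=0.
\end{equation}

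By (\ref{complement}), the form \(\theta\perp-\pi\) has Witt index \(N-i\) at all points of \(B\) with values in \(\pi\)-maximal fields. Hence \(x'=[Q(\theta\perp-\pi)]\) satisfies \(\prod_{j=0}^{N-i}(x'-2j)=0\) by the same argument.

Let us compute \(x'\) directly. The quadric consists of the points \([v:y]\) with \(\theta(v)=\pi(y)\). The locus \(v=0\) is negligible, and elsewhere we normalize \(v\). Over the locus \(\theta(v)=0\), the points with \(y\neq0\) are negligible and the points with \(y=0\) contribute \(x\). The locus \(\theta(v)\neq0\) has class \(N-x\), and the points over it contribute \(2(N-x)\) by (M3). So \(x'=2N-x\), and we obtain
\begin{equation}\label{upper}
\prod_{j=i}^{N}(x-2j)=0.
\end{equation}
The polynomials in (\ref{lower}) and (\ref{upper}) have greatest common divisor \(x-2i\) over \(\Q\). Hence \(x=2i\) in \(R\).
\end{proof}
\begin{proposition}\label{average}
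Let \(\alpha,\beta\subseteq\pi\) be subforms over \(k\), neither of dimension \(n\). Then there are a \(\pi\)-maximal \(L/k\) and \(b\in L^*\) such that \(\dan(\alpha\perp-b\beta)_L\neq n\).
\end{proposition}
\begin{proof}
Put \(r=\dim\alpha\) and \(s=\dim\beta\). If \(rs=0\), any \(L\) and \(b\) will do, so let \(r,s>0\). For \(\gamma\subseteq\pi\), let \(B_{\gamma}\) be the variety of normalized vectors on which \(\gamma\) does not vanish. Since \(Q(\gamma)\) is negligible, we have
\[\mu(B_{\pi})=2n,\qquad\mu(B_{\alpha}\times B_{\beta})=rs.\]
Consider the form \(\theta=\alpha\perp-\pi(z)\beta\), where \(z\in B_{\pi}\). If the statement is false, Proposition \ref{fubini} applies with \(2i=r+s-n\) and gives
\[\mu(Q(\theta))=2n(r+s-n).\]

The variety \(Q(\theta)\) consists of the \((z,[x:y])\) with \(\alpha(x)=\pi(z)\beta(y)\). The locus where both sides vanish is negligible. On its complement we normalize \(y\) and write \(x=\lambda x_0\) with \(x_0\) normalized. The equation becomes
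\[\pi(z/\lambda)=\alpha(x_0)/\beta(y),\qquad(x_0,y)\in B_{\alpha}\times B_{\beta}.\]
The map \((z,\lambda)\mapsto z/\lambda\) is a piecewise isomorphism from \(B_{\pi}\times\mathbb{G}_m\) onto \(\{\pi\neq0\}\subseteq\A^{2n}\). So \(\mu(Q(\theta))=2rs\) by (M3). Comparing the two values yields \((n-r)(n-s)=0\), a contradiction.
\end{proof}
\begin{coro}\label{pfister}
For every form \(q\) of even dimension over \(k\), there are a \(\pi\)-maximal \(L/k\) and a Pfister form \(\psi\) of dimension \(n\) over \(L\) such that \(\dan(q_L\perp-\psi)\neq n\).
\end{coro}
\begin{proof}
For \(2^j\leq n\), we construct a \(\pi\)-maximal field \(L_j\) and a Pfister form \(\psi_j\) of dimension \(2^j\) over it with \(\dan(q\perp-\psi_j)\neq n\). As \(n\) is even, we can take any \(L_0\) and \(\psi_0=\langle1\rangle\).

Suppose \(2^j<n\). The forms \(\alpha=(q\perp-\psi_j)_{an}\) and \(\beta=(\psi_j)_{an}\) are subforms of \(\pi\) over \(L_j\), and neither has dimension \(n\). Proposition \ref{average} over the base field \(L_j\) gives a field \(L_{j+1}\) and a scalar \(b\). We set \(\psi_{j+1}=\psi_j\perp b\psi_j\).
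\end{proof}
\begin{theorem}\label{inertia}
Let \(q_1,q_2\) be forms of dimension \(N\) over a field \(K\).
\begin{enumerate}
\item They are non-isometric if and only if there exist an extension \(L/K\), a Pfister form \(\psi\) over \(L\), scalars \(b_1,b_2\in L^*\) and subforms \(w_i\subseteq(q_i)_L\) with
\[w_i\subseteq b_i\psi,\qquad b_1b_2\notin D(\psi),\qquad\dim w_1+\dim w_2>N.\]
\item If \(N\) is even and the forms are non-isometric and motivically equivalent, one can take \(\dim w_1=\dim w_2=N/2+1\).
\end{enumerate}
In both statements \(L\) can be chosen perfect.
\end{theorem}
\begin{proof}
Suppose that such data exist and \(q_1\cong q_2\). The form \(\psi\) is anisotropic, since \(D(\psi)\neq L^*\). The subspaces carrying \(w_1\) and \(w_2\) share a nonzero vector. Its value lies in \(b_1D(\psi)\cap b_2D(\psi)\), which is empty. This is a contradiction.

Conversely, suppose \(q_1\not\cong q_2\). By (Q3) and Proposition \ref{maximal}, there are an extension \(L/K\) and a Pfister form \(\pi\) of dimension \(2n\geq2\) such that \(L\) is \(\pi\)-maximal and
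\[q_1-q_2=\pi=-\pi\quad\text{in }W(L).\]
Write \((q_i)_L=q_i'\perp s_i\HH\) with \(q_i'\) anisotropic. By (\ref{complement}) we have \(\dim q_1'+\dim q_2'=2n\), hence \(s_1+s_2=N-n\).

We first find, after enlarging \(L\), a Pfister form \(\psi\), scalars with \(b_1b_2\notin D(\psi)\), and common subforms \(w_i'\) of \(q_i'\) and \(b_i\psi\) with \(\dim w_1'+\dim w_2'>n\). There are three cases.
\begin{enumerate}
\item[(a)] One of the \(q_i'\), say \(q_1'\), has dimension greater than \(n\). Over \(L(t)\), take \(\psi=\pi\), \(b_1=1\), \(b_2=t\), \(w_1'=q_1'\) and \(w_2'=0\).
\item[(b)] Both have dimension \(n=1\). Take \(\psi=\langle1\rangle\) and \(w_i'=q_i'=\langle b_i\rangle\).
\item[(c)] Both have dimension \(n\geq2\). By Corollary \ref{pfister}, after enlarging the \(\pi\)-maximal field \(L\), there is a Pfister form \(\psi\) of dimension \(n\) with \(\dan(q_1'\perp-\psi)\neq n\). The \(q_i'\) stay anisotropic, being subforms of \(\pi\). By (\ref{complement}),
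\[\dan(q_1'\perp-\psi)+\dan(q_2'\perp-\psi)=2n,\]
so by symmetry we may assume \(\dan(q_1'\perp-\psi)<n\). Then \(\psi\) is not hyperbolic, so \(\psi\subseteq\pi\), and \(\pi\cong\psi\perp-c\psi\) with \(c\notin D(\psi)\). In \(W(L)\) we have
\[q_2'-c\psi=q_1'-\pi-c\psi=q_1'-\psi.\]
Hence both \(q_1'\perp-\psi\) and \(q_2'\perp-c\psi\) have Witt index greater than \(n/2\). Take \(b_1=1\) and \(b_2=c\). Then (Q5) gives \(w_1'\) and \(w_2'\), each of dimension \(n/2+1\).
\end{enumerate}

Now put \(s=\max(s_1,s_2)\) and replace \(L\) by the perfect closure of \(L(t_1,\dots,t_s)\). Replace \(\psi\) by \(\psi\otimes\langle1,t_1\rangle\otimes\dots\otimes\langle1,t_s\rangle\). By (Q4), the form \(\psi\perp-b_1b_2\psi\) is still anisotropic, so \(b_1b_2\notin D(\psi)\). The forms
\[w_i=w_i'\perp b_i\langle t_1,\dots,t_{s_i}\rangle\]
are subforms of \(q_i\) and of \(b_i\psi\), and their dimensions add up to more than \(n+(N-n)=N\). This proves (1).

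Under the assumptions of (2), the \(q_i'\) have the same even dimension, so we are in case (c). Then \(\dim w_i=n/2+1+(N-n)/2=N/2+1\).
\end{proof}

\section{The Torelli Theorem}\label{sectorelli}
Let \(T\) be a smooth connected variety over \(k\) with \(O(T)^*=k^*\) and \(\Pic(T)=0\). The case \(T=pt\) suffices for everything except Theorem \ref{twisted}. We work in the category \(DM(T,\Z/2)\) of Voevodsky motives (see \cite{CD}), with unit \(\one\). We denote by \(M(X)\) the motive of a smooth \(T\)-scheme \(X\), and by \(H^{*,*}\) motivic cohomology modulo \(2\). Thus
\[H^{1,1}(T)=H^1_{et}(T,\mu_2)=k^*/k^{*2},\]
and we write \((a)\) for the class of \(a\).

Let \(m\geq1\), and let \(q_1,q_2\) be forms on \(O_T^{\oplus(2m+2)}\). Denote by \(Q_i\subseteq P=\PP^{2m+1}_T\) their quadrics and put \(U_i=P\setminus Q_i\). Let \(u_i\in H^{1,1}(U_i)\) be the class of the double covering \(\{q_i=1\}\longrightarrow U_i\). Its value at a point \([x]\) is \((q_i(x))\), and its residue along \(Q_i\) is \(1\). Suppose that a morphism \(\varphi:M(Q_1)\longrightarrow M(Q_2)\), that is, an element of \(Ch^{2m}(Q_1\times_TQ_2)\), satisfies
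\begin{equation}\label{pair}
\varphi_*(h^m)=h^m,\qquad\varphi^*(h^{m+1})=h^{m+1}.
\end{equation}

Put \(\mathbb{T}=\one(m+1)[2m+2]\), and let \(\iota:\mathbb{T}\longrightarrow M(P)\) be the class of a linear subspace of dimension \(m+1\). The composite of \(\iota\) with the Gysin map \(M(P)\longrightarrow M(Q_i)(1)[2]\) is the cycle \(h^m\in Ch^m(Q_i)\). Set \(\varphi_1=Id\) and \(\varphi_2=\varphi\). By the first equation in (\ref{pair}), for \(i=1,2\) we can choose a morphism of distinguished triangles
\[
\xymatrix
{
C\ar[r]^-c\ar[d]_{f_i}&\mathbb{T}\ar[r]^-{h^m}\ar[d]_{\iota}&M(Q_1)(1)[2]\ar[r]^-{\delta}\ar[d]_{\varphi_i(1)[2]}&C[1]\ar[d]\\
M(U_i)\ar[r]&M(P)\ar[r]&M(Q_i)(1)[2]\ar[r]&M(U_i)[1]
}
\]
whose upper row does not depend on \(i\) and whose lower row is the Gysin triangle. The left square gives
\begin{equation}\label{powers}
f_i^*(h^{m+1})=c,\qquad f_i^*(h^j)=0\quad\text{for }j>m+1.
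\end{equation}
The residue of \(u_ih^{m+1}\) is \(h^{m+1}\in Ch^{m+1}(Q_i)\). By the right square and the second equation in (\ref{pair}), the two classes \(f_i^*(u_ih^{m+1})\) have the same composite with \(\delta[-1]\). So their difference factors through \(c\). That is, there is an \(a\in k^*\) such that
\begin{equation}\label{mult}
f_2^*(u_2h^{m+1})-f_1^*(u_1h^{m+1})=(a)\cdot c.
\end{equation}
\begin{definition}
Any \(a\in k^*\) obtained in this way is called a multiplier of \(\varphi\).
\end{definition}
\begin{proposition}\label{sign}
Let \(a\) be a multiplier of \(\varphi\), and let \(L\) be a perfect extension of \(k(T)\). Let \(\psi\) be a Pfister form over \(L\) and \(b_1,b_2\in L^*\). Suppose that, for \(i=1,2\), the forms \((q_i)_L\) and \(b_i\psi\) have a common subform \(w_i\) of dimension \(m+2\). Then \(ab_1b_2\in D(\psi)\).
\end{proposition}
\begin{proof}
We pull everything back to \(L\). We may assume that \(\psi\) is anisotropic. After multiplying \(b_i\) by an element of \(D(\psi)\), we may also assume \(b_i\in D(w_i)\).

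Let \(Y=Q(\psi)\), let \(\mathcal{X}\) be the motive of its \v{C}ech simplicial scheme, and let \(\widetilde{\mathcal{X}}\) be the cone of \(\mathcal{X}\longrightarrow\one\). Let \(\mathcal{T}\) be the Verdier quotient of \(DM(L,\Z/2)\) by the tensor ideal of objects annihilated by \(\widetilde{\mathcal{X}}\). The motive of a smooth variety that maps to \(Y\) vanishes in \(\mathcal{T}\) (see \cite[Appendix B]{Vo}). In particular, so does the motive of the quadric of any subform of \(w_1\) or \(w_2\). We prove three claims.
\begin{enumerate}
\item[(a)]\textit{We have \(f_i^*(u_ih^{m+1})=(b_i)\cdot c\) in \(\mathcal{T}\).}

Choose a vector \(x\) in the space of \(w_i\) with \(q_i(x)=b_i\), and a subspace \(W\ni x\) of that space of dimension \(m+1\). Put \(U_W=\PP(W)\cap U_i\). By the Gysin triangle, \(M(U_W)\longrightarrow M(\PP(W))\) is an isomorphism in \(\mathcal{T}\). By the projective bundle theorem, we can therefore write
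\[(u_i+(b_i))|_{U_W}=\sum_{j=0}^m\alpha_jh^j,\qquad\alpha_j\in\Hom_{\mathcal{T}}(\one(j)[2j],\one(1)[1]).\]
Restriction to the point \([x]\) shows that \(\alpha_0=0\). The subvariety \(U_W\subseteq U_i\) has class \(h^{m+1}\). Composing with its Gysin map and using the projection formula, we obtain
\[(u_i+(b_i))h^{m+1}=\sum_{j=1}^m\alpha_jh^{m+1+j}\]
as morphisms out of \(M(U_i)\) in \(\mathcal{T}\). Now apply \(f_i^*\) and (\ref{powers}).
\item[(b)]\textit{The morphism \(c\) has a section in \(\mathcal{T}\).}

The cycle \(h^m\) on \(Q_1\) is the class of \(Q(w_1)\). So \(h^m:\mathbb{T}\longrightarrow M(Q_1)(1)[2]\) factors through \(M(Q(w_1))(1)[2]\), which is zero in \(\mathcal{T}\).
\item[(c)]\textit{If \(b\in L^*\) and \((b):\one\longrightarrow\one(1)[1]\) vanishes in \(\mathcal{T}\), then \(b\in D(\psi)\).}

The morphism \((b)\) factors through an object annihilated by \(\widetilde{\mathcal{X}}\). So its composite with \(\one(1)[1]\longrightarrow\widetilde{\mathcal{X}}(1)[1]\) is zero, and it lifts to \(\mathcal{X}(1)[1]\). For a smooth projective \(Z\) of dimension \(e\), we have
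\[\Hom(\one,M(Z)(1)[1+j])=H^{2e+1+j,e+1}(Z),\]
which vanishes for \(j>0\). The skeletal filtration of \(\mathcal{X}\) has graded pieces \(M(Y^{j+1})[j]\), so \((b)\) lifts further to \(M(Y)(1)[1]\). For \(j=0\), the group above is generated by units of the residue fields of closed points of \(Z\), and its map to \(L^*/L^{*2}\) is given by norms. Thus \(b\) is, up to a square, a product of norms from finite extensions over which \(\psi\) is isotropic. So \(b\in D(\psi)\) by (Q1).
\end{enumerate}
By (\ref{mult}) and (a), we have \((ab_1b_2)\cdot c=0\) in \(\mathcal{T}\). The statement follows from (b) and (c).
\end{proof}
\begin{coro}\label{similar}
Suppose that \(\varphi\) satisfies (\ref{pair}) and that \(q_1,q_2\) are motivically equivalent over \(k(T)\). Then \(q_1\cong aq_2\) over \(k(T)\) for every multiplier \(a\in k^*\) of \(\varphi\).
\end{coro}
\begin{proof}
Otherwise, apply Theorem \ref{inertia}, (2) to \(q_1\) and \(aq_2\). Over a perfect extension of \(k(T)\) we get subforms \(w_i\subseteq q_i\) of dimension \(m+2\) with
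\[w_1\subseteq b_1\psi,\qquad w_2\subseteq ab_2\psi,\qquad b_1b_2\notin D(\psi).\]
But Proposition \ref{sign} gives \(a^2b_1b_2\in D(\psi)\).
\end{proof}

We can now prove the main theorem.
\begin{theorem}\label{torelli}
For smooth projective quadrics \(Q_1,Q_2\) of dimension \(d\geq1\) over \(k\), the conditions (1)--(5) of Theorem \ref{main} are equivalent.
\end{theorem}
\begin{proof}
The functors from the \(\A^1\)-homotopy category to \(\widetilde{DM}(pt)\), and from there to \(DM(pt,\Z/2)\), are monoidal, and Chow motives form a full subcategory of the latter. This gives (1)\(\Rightarrow\)(2)\(\Rightarrow\)(3)\(\Rightarrow\)(4). An isomorphism of varieties preserves the canonical class \(-dh\) and hence \(h\), so (1)\(\Rightarrow\)(5).

Assume (4), and let \(\varphi\) be the isomorphism. If \(d\leq2\), then (1) holds by Proposition \ref{equiv}, (1) and (2). If \(d\geq3\), we have \(Ch^1(Q_i)=\{0,h\}\) and \(Ch_d(Q_i)=\{0,1\}\), so \(\varphi^*(h)=h\) and \(\varphi_*(1)=1\). Since \(\varphi\) is compatible with the diagonals, \(\varphi^*\) is a ring isomorphism and \(\varphi_*(\varphi^*(x)\cdot y)=x\cdot\varphi_*(y)\). Hence (5) holds.

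Assume (5). The two forms are motivically equivalent by Proposition \ref{equiv}, (3). They are similar by Proposition \ref{equiv}, (2) if \(d\) is odd, and by Corollary \ref{similar} with \(T=pt\) if \(d\) is even. This gives (1).
\end{proof}
\begin{remark}\label{imperfect}
The conditions (1), (2), (4) and (5) are equivalent over every field of characteristic different from \(2\). Indeed, (1) implies the others, and each of them passes to the perfect closure. Forms that are similar over the perfect closure are similar, because this extension preserves square classes and anisotropy.
\end{remark}

There are non-isomorphic orthogonal involutions that become isomorphic after generic splitting of the algebra (see \cite{QT}). So the next theorem does not follow from Theorem \ref{torelli} by extension of scalars. The point is that the multiplier lies in \(k\).
\begin{theorem}\label{twisted}
Let \(X_1,X_2\) be varieties over \(k\) that become smooth quadrics of dimension \(d\geq3\) over \(\bar{k}\). Suppose that their integral Chow motives are isomorphic compatibly with the diagonals, for example that they are \(\A^1\)-weakly equivalent. Then \(X_1\cong X_2\).
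\end{theorem}
\begin{proof}
Let \(\varphi\) be the isomorphism. The variety \(X_i\) is the involution variety of a central simple algebra \(A_i\) of degree \(N=d+2\) with an orthogonal involution \(\sigma_i\) (see \cite{Ta} and \cite{KMRT}). An extension \(L/k\) splits \(A_i\) if and only if
\[\Pic((X_i)_L)\longrightarrow\Pic((X_i)_{\bar{L}})=\Z h\]
is surjective. So \(A_1\) and \(A_2\) have the same splitting fields. By Amitsur's theorem they generate the same subgroup of the Brauer group. It has order at most \(2\), so we may assume \(A_1=A_2=A\). If \(A\) is split, Theorem \ref{torelli} applies. So let \(A\) be non-split. Then \(N=2m+2\) is even, and \(\sigma_2(x)=s\sigma_1(x)s^{-1}\) for some \(s\in A^*\) with \(\sigma_1(s)=s\).

Let \(S\) be the Severi--Brauer variety of \(A\), and let \(T_0\) be the complement of the zero section in a generator of \(\Pic(S)\cong\Z\). Then \(\Pic(T_0)=0\) and \(O(T_0)^*=k^*\). Over \(T_0\) we have \(A=End(V)\) for a vector bundle \(V\). The involution \(\sigma_1\) is adjoint to a symmetric bilinear form \(\beta\) on \(V\) with values in a line bundle, which is trivial. Trivialize \(\det(V)\), and let \(T\longrightarrow T_0\) be the resulting \(SL_N\)-torsor of frames. It is Zariski locally trivial. Hence \(\Pic(T)=0\), \(O(T)^*=k^*\), and \(k(T)\) is purely transcendental over \(k(S)\). The forms
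\[q_1(v)=\beta(v,v),\qquad q_2(v)=\beta(v,s^{-1}v)\]
on \(O_T^{\oplus N}\) have quadrics \(Q_i=X_i\times T\).

We have \(\Pic(Q_i)=\Z h\), because this holds for the generic fibre, the fibres over \(T\) are integral and \(\Pic(T)=0\). As in the proof of Theorem \ref{torelli}, the base change of \(\varphi\) to \(T\) therefore satisfies \(\varphi_*(h^j)=h^j\) and \(\varphi^*(h^j)=h^j\) modulo \(2\) for all \(j\). By Proposition \ref{equiv}, (3) and Corollary \ref{similar}, there is an \(a\in k^*\) such that \(q_1\perp-aq_2\) is hyperbolic over \(k(T)\).

Under Morita equivalence, this form corresponds to the hermitian form \(\langle1,-as^{-1}\rangle\) over \((A,\sigma_1)\), which is defined over \(k\). So the latter is hyperbolic over \(k(T)\), and hence over \(k(S)\). By Karpenko's theorem, an orthogonal involution that is hyperbolic over the function field of the Severi--Brauer variety is hyperbolic (see \cite[Theorem 1.1]{K}). So \(\langle1\rangle\cong\langle as^{-1}\rangle\) over \(k\). The adjoint involutions of these two forms are \(\sigma_1\) and \(\sigma_2\). They are thus conjugate, and \(X_1\cong X_2\).
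\end{proof}

Finally, we turn to MW-motives without the diagonal.
\begin{proposition}\label{mw}
Let \(Q_1,Q_2\) be smooth quadrics of dimension \(2m\) over \(k\) with \(m\) odd. Suppose that \(Ch^m(Q_1)\) and \(Ch^m(Q_2)\) are generated by \(h^m\). If their MW-motives are isomorphic, then \(Q_1\cong Q_2\).
\end{proposition}
\begin{proof}
Let \(\varphi\) be the induced isomorphism of Chow motives. By \cite[Theorem 4.13]{Y}, for every smooth \(X\) the functor \(\widetilde{DM}(pt)\longrightarrow DM(pt)\) induces a map
\[\Hom_{\widetilde{DM}(pt)}(\Z(X),\Z/\eta(m)[2m])\longrightarrow CH^m(X)\oplus CH^{m+1}(X),\]
where \(\Z(X)\) is the MW-motive of \(X\) and \(\eta\) is the Hopf map. Its image consists of the pairs \((x,y)\) with \(Sq^2(x)=y\) modulo \(2\). It follows that \(\varphi^*\) commutes with \(Sq^2\) on \(Ch^m\).

The assumption on \(Ch^m\) gives \(\varphi_*(h^m)=h^m\) and \(\varphi^*(h^m)=h^m\) modulo \(2\). As \(m\) is odd, we get
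\[\varphi^*(h^{m+1})=\varphi^*(Sq^2(h^m))=Sq^2(h^m)=h^{m+1}.\]
Now apply Proposition \ref{equiv}, (1) and Corollary \ref{similar}.
\end{proof}
The forms in the next proof are generic half-neighbours. Non-similar half-neighbours are known from the work of Izhboldin and Hoffmann (see \cite{Ho1}). We include the short argument that we need.
\begin{theorem}\label{finer}
For every \(e\geq3\) there are a field \(k\supseteq\mathbb{C}\) and quadrics \(Q_1,Q_2\) of dimension \(2^e-2\) over \(k\) whose integral Chow motives are isomorphic and whose MW-motives are not.
\end{theorem}
\begin{proof}
Put \(n=2^e\), \(r=e+1\) and \(m=n/2-1\). Over \(k_0=\mathbb{C}(t_1,\dots,t_r)\), consider the anisotropic form
\[\pi=\langle1,t_1\rangle\otimes\dots\otimes\langle1,t_r\rangle,\]
whose diagonal entries are the monomials \(t^v\) with \(v\in\F_2^r\). Let \(G\) be the Grassmannian of \(n\)-planes in its space, \(k=k_0(G)\), and let \(W\) be the generic \(n\)-plane. Put \(q_1=\pi|_W\), \(q_2=\pi|_{W^{\perp}}\) and \(Q_i=Q(q_i)\). By Proposition \ref{mw}, it suffices to prove the following.
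\begin{enumerate}
\item[(a)]\textit{The Chow motives are isomorphic.}

Over any extension of \(k\), either \(\pi\) is anisotropic and so are \(q_1\) and \(q_2\), or \(\pi\) is hyperbolic and \(q_1\cong-q_2\). Apply Proposition \ref{equiv}, (1).
\item[(b)]\textit{The group \(CH^m(Q_i)\) is generated by \(h^m\).}

Since \(W^{\perp}\) is also generic, we may take \(i=1\). The variety of pairs consisting of an isotropic line \(l\) and an \(n\)-plane \(W'\supseteq l\) is a Grassmann bundle over \(Q(\pi)\), and \(Q_1\) is its generic fibre over \(G\). The Chern classes of \(W'/l\) restrict to powers of \(h\) on \(Q_1\). Hence \(CH^*(Q(\pi))\longrightarrow CH^*(Q_1)\) is surjective.

By Rost's theorems, the motive of \(Q(\pi)\) is \(\bigoplus_{j=0}^{n-1}R(j)[2j]\), where \(CH^0(R)=\Z\) and \(CH^j(R)=0\) for \(0<j<n/2\) (see \cite{KM}). So \(CH^m(Q(\pi))\cong\Z\). It is generated by \(h^m\), which is a generator over the algebraic closure.
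\item[(c)]\textit{The forms \(q_1\) and \(q_2\) are not similar.}

Choose a set \(\Sigma_0\subseteq\F_2^4\) of eight elements containing \(0\), the four basis vectors and their sum. Put \(\Sigma=\Sigma_0\times\F_2^{r-4}\). Then \(|\Sigma|=n\) and \(\Sigma+\Sigma=\F_2^r\). So every translate of \(\Sigma\) meets \(\Sigma\), and the complement \(\Sigma^c\) is not a translate.

Let \(z_1,\dots,z_p\) be local parameters of \(G\) at the coordinate subspace indexed by \(\Sigma\). They embed \(k\) in
\[\Omega=\mathbb{C}((t_1))\cdots((t_r))((z_1))\cdots((z_p)).\]
By Hensel's lemma, \(q_1\) and \(q_2\) become over \(\Omega\) the diagonal forms with entries \(t^v\) for \(v\in\Sigma\) and \(v\in\Sigma^c\) respectively. By Springer's theorem, \(W(\Omega)\) is the group ring over \(\F_2\) of \(\Omega^*/\Omega^{*2}=\F_2^{r+p}\), on which scalars act by translations. So the two forms are not similar over \(\Omega\).\qedhere
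\end{enumerate}
\end{proof}

\end{document}
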